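\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Hch}{H_{\rm ch}}
\newcommand{\Next}{N_{\rm ext}}

\title{The light cone of the Bose--Hubbard model at bounded energy density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

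\begin{abstract}
We determine the light cone of the standard, time-independent Bose--Hubbard model for initial states of bounded energy density. In dimensions $d=2,3,4$, the shortest time in which a signal can cross a distance $R$ is $R^{(5-d)/4+o(1)}$. For $d\ge5$ this time stays bounded. For Mott states, our upper bound replaces the light cone $t^d$ of Kuwahara, Vu, and Saito by $t^{(d+3)/4+\epsilon}$, which is $t^{5/4+\epsilon}$ in the plane. Our lower bound shows that in every dimension $d\ge2$ there is no finite Lieb--Robinson velocity for translation-invariant states with stretched exponential density bounds. The upper bound combines ballistic energy transport with a multiscale argument. For the lower bound we prove that a dense line of bosons in empty space carries sound at the Bogoliubov speed for stretched exponentially long times.
\end{abstract}
\maketitle

\section{Introduction}

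The theorem of Lieb and Robinson \cite{LR} says that signals in a spin system with bounded short-range interactions travel at a finite speed. For lattice bosons the interactions are unbounded. A speed limit can then be expected only for a restricted class of initial states, and there are simple models in which signals accelerate \cite{EG}. The central example is the Bose--Hubbard model
\begin{equation}\label{H}
H=-J\sum_{\{x,y\}:\,x\sim y}(b_x^*b_y+b_y^*b_x)+\frac U2\sum_x n_x(n_x-1),\qquad J,U\in\R\setminus\{0\}.
\end{equation}
Linear or almost linear light cones are known near stationary states \cite{KS,YL}, across empty regions \cite{FLS}, and in one dimension \cite{YL}. For general states of controlled density, Kuwahara, Vu, and Saito \cite{KVS} obtained a light cone of radius $t^d$, up to logarithms. Elgart and Lemm \cite{EL} recently found a much shorter proof; see also the review \cite{LRu}. These results allow arbitrary time-dependent density interactions, and in that generality $t^d$ is attained \cite{KVS}.

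This leaves open what happens in the model \eqref{H} itself. Kuwahara and Lemm \cite[Questions 1 and 1$'$]{KL} asked whether a time-independent model has a finite speed in states of bounded density, and whether $t^d$ can be improved in states of bounded energy density. They improved it for translation-invariant states and a repulsion $n_x^p$ with large $p$, and they singled out $p=2$ as the main open case.

We answer both questions for \eqref{H}, with bounded density understood through moments as in \cite{KVS,EL}. The speed is not finite when $d\ge2$. At bounded energy density we find the exact exponent of the light cone:
\begin{center}
\begin{tabular}{l|ccc}
 & $d=2$ & $d=3$ & $d=4$\\ \hline
controlled density, upper bound \cite{KVS,EL} & $t^2$ & $t^3$ & $t^4$\\
controlled density, upper bound (this paper) & $t^{5/4}$ & $t^{3/2}$ & $t^{7/4}$\\
bounded energy density, sharp (this paper) & $t^{4/3}$ & $t^2$ & $t^4$
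\end{tabular}
\end{center}
The exponent has a simple origin. A region of size $R$ holds energy $R^d$. Placed on a line, this energy supports a density $\nu$ with $\nu^2R\approx R^d$. Sound on that line has speed $\sqrt\nu$, so it crosses the region in time $R^{(5-d)/4}$. We prove that this process takes place and that nothing is faster.

The upper bound has three ingredients. The first is ballistic transport of energy. We prove it with exponential weights, which \cite{EL} used for the particle number; local energies were used for $\phi^4$ lattices in \cite{SKK}. The second is that occupations up to $q$ give a velocity $\sqrt q$ rather than $q$. This comes from closed equations for commutators, in the spirit of \cite{WH} and of classical results \cite{MPPT,BCDM}. The third is a multiscale argument showing that only the average energy per layer matters. It takes the place of the path expansion in \cite{EL}. The final assembly follows the concatenation of short times in \cite{KS} and the reduction to a ball in \cite{EL}.

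Translation-invariant states with dense lines were proposed as an obstruction in \cite[Appendix A]{KL}. The difficulty is to control their dynamics. The line is gapless and only metastable, and in $d=2,3$ it has to be followed far beyond the range of the harmonic approximation. We remove the leakage into the surrounding vacuum by a normal form of the type in \cite{ADHH}. We then derive the wave equation from a convexity inequality for the ground state energy, with errors that do not depend on the length of the line. This step is a zero-temperature relative of the relative entropy method \cite{Yau}. It is guided by the view that sound is forced by the joint conservation of particle number and winding \cite{DHM}.

\section{Setup and main results}

\subsection{Hamiltonian and dynamics}
Let $\Lambda$ be a finite subgraph of $\Z^d$ or a torus $(\Z/L\Z)^d$, with graph distance $\dist$. The Hamiltonian \eqref{H} acts on the bosonic Fock space over $\Lambda$, and $\tau_tB=e^{itH}Be^{-itH}$.

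\subsection{Notation}
We write $[Y]_R=\{x:\dist(x,Y)\le R\}$. Spectral projections are denoted by $\one(\cdot)$, and $\Pi_q(X)=\prod_{x\in X}\one(n_x\le q)$. The constants $C,c>0$ may depend on $d,J,U$ and on fixed parameters such as $\epsilon$ and $E$. They never depend on $\Lambda$.

\subsection{Main results}
A state $\rho$ has \emph{energy density at most $E$} if $\tr\rho n_x^2\le E$ for all $x$. The largest influence across a distance $R$ in time $T$ is
\[
\mathcal I_E(R,T)=\sup\big|\tr\rho\,(A^*\tau_t(B)A-\tau_tB)\big|.
\]
The supremum runs over $\Lambda$, $|t|\le T$, unitaries $A$, observables $\|B\|\le1$, and states $\rho$, subject to two conditions. The support $Y$ of $B$ has diameter at most $10dR$, and $A$ is supported outside $[Y]_R$. Both $\rho$ and $A\rho A^*$ have energy density at most $E$.

\begin{theorem}[Main result]\label{main}
Let $d\in\{2,3,4\}$ and $E,\epsilon>0$. For all large $R$,
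\[
\mathcal I_E\big(R,R^{\frac{5-d}4-\epsilon}\big)\le CR^{-\epsilon},\qquad
\mathcal I_E\big(R,CR^{\frac{5-d}4}\big)\ge c .
\]
If $d\ge5$, then $\mathcal I_E(R,C)\ge c$ for all large $R$. The lower bounds are attained by translation-invariant states on tori.
\end{theorem}

Theorem \ref{main} follows from two more flexible statements.

\begin{theorem}[Lieb--Robinson bound]\label{upper}
Let $d\ge1$ and $\epsilon>0$. There are $C,c>0$ with the following property. Let $r\in\mathbb N$, $\cE\ge r^d$, $|t|\le r$, and
\[
R\ge 2r+Cr^\epsilon(\cE/r)^{1/4}|t| .
\]
Let $\Pi$ project onto the configurations with
\[
\sum_xe^{-\dist(x,z)/r}(n_x^2+1)\le\cE\qquad\text{for all }z\in[Y]_R .
\]
For every $B$ supported in $Y$ with $\|B\|\le1$, there is $B(t)$ supported in $[Y]_R$ with $\|B(t)\|\le1$ and
\[
\|\Pi(\tau_tB-B(t))\Pi\|\le C\big(\cE\,|[Y]_R|\big)^Ce^{-r^c}.
\]
\end{theorem}

\begin{theorem}[Signal along a dense line]\label{lower}
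Let $d\ge2$. There are $\kappa_0,c>0$ and $K\in\mathbb N$ with the following property. Let $\nu$ be a large integer, and let $L\in K\mathbb N$ satisfy $\nu^{1/2}\le L\le\exp(\nu^{\kappa_0})$. On $(\Z/L\Z)^d$ there are a translation-invariant state $\rho$, a unitary $A$, and an observable $\|B\|\le1$ such that
\[
\big|\tr\rho\,(A^*\tau_t(B)A-\tau_tB)\big|\ge c\qquad\text{at }t=\frac L{4\sqrt{2|JU|\nu}} .
\]
Both $A$ and $B$ are functions of the occupation numbers, and their supports are at distance at least $L/8$. For every increasing $F\ge0$,
\begin{equation}\label{dens}
\tr\rho F(n_x)\le F(0)+L^{1-d}\big(F(2\nu)+\nu^{1/2}F(\nu^{1/2})\big).
\end{equation}
\end{theorem}

\begin{corollary}[Application to controlled-density initial states]\label{cor}
Let $\epsilon,p>0$, $|t|\ge1$, and let $B$ be supported in $Y$ with $\|B\|\le1$.
\begin{enumerate}
\item[(i)] For $q\ge1$ there is $B(t)$ supported in $[Y]_R$, $R=Cq^{1/2}|t|^{(d+3)/4+\epsilon}$, with
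\[
\|\Pi_q(\Lambda)(\tau_tB-B(t))\Pi_q(\Lambda)\|\le C(q|t||Y|)^Ce^{-|t|^c}.
\]
\item[(ii)] Suppose that $\sup_x\tr\rho n_x^j\le K_j$ for all $j$. There is $B(t)$, independent of $\rho$ and supported in $[Y]_R$, $R=C|t|^{(d+3)/4+\epsilon}$, with
\[
\|\rho^{1/2}(\tau_tB-B(t))\rho^{1/2}\|_1\le C'|Y|^C|t|^{-p}.
\]
Here $C'$ depends also on $p$ and the $K_j$.
\item[(iii)] Let $d\ge2$ and $0<\kappa<\kappa_0$. On arbitrarily large tori there are translation-invariant states with $\tr\rho e^{n_x^\kappa}\le3$ in which a signal of strength $c$ covers the distance $L/8$ at speed at least $c(\ln L)^{1/(2\kappa)}$.
\end{enumerate}
\end{corollary}

\begin{remark}[Scope]
Part (iii) rules out a finite velocity under the hypothesis on the state made in \cite{KVS,EL}. The states in Theorem \ref{lower} contain one dense line at a uniformly random position. The operators $A$ and $B$ act on slabs and do not depend on that position, so the averaging does not weaken the signal. These states do not have a deterministic bound $n_x\le q$. For such states, including Mott states, we prove only the upper bound (i). Whether their light cone is linear remains open.
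\end{remark}

\section{Bounds on energy transport}\label{sec:energy}

Let $X$ be a subgraph of $\Lambda$. Given functions $g_x:\mathbb N_0\to[0,1]$, put $\tilde b_x=g_x(n_x)b_x$. Let $H^g$ be the operator \eqref{H} on $X$ with $b_x$ replaced by $\tilde b_x$ in the hopping term. We write $H^g=\sum_ah_a$, where $a$ runs over sites and edges. For an integer $k$ and a weight $w:X\to(0,1]$, set
\[
\hat E_w=\sum_{x\in X}w_x(n_x^2+k^2).
\]
For a set $S$, we write $\hat E_S$ for the same sum with $w$ replaced by the indicator of $S$.

\begin{proposition}[Bound on energy transport]\label{energy}
There are $k_0$ and $C_1\ge1$ with the following property. Let $k\ge k_0$ and $\ell\ge1$, and suppose that $|\ln w_x-\ln w_y|\le1/\ell$ for $x\sim y$. For all $g$, $\mu\ge k^2$, and $|t|\le\ell$,
\[
\big\|\hat E_w\one(\hat E_w>C_1\mu)\,e^{-itH^g}\,\one(\hat E_w\le\mu)\big\|\le\mu e^{-k}.
\]
In particular, without the factor $\hat E_w$ the norm is at most $e^{-k}$.
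\end{proposition}

\begin{proof}
We work in a sector of fixed particle number. Give each edge the weight of one of its endpoints, and put
\[
\mathcal M=\hat E_w+\mu,\qquad
\mathcal T=\frac2U\sum_{\text{edges }e}w_eh_e-\sum_xw_xn_x,\qquad
\mathcal K=\mathcal M+\mathcal T .
\]
Up to a constant, $\mathcal K=\frac2U\sum_aw_ah_a$. Hence
\[
[H^g,\mathcal K]=\frac1U\sum_{a,b}(w_b-w_a)[h_a,h_b].
\]
Only overlapping $a,b$ contribute, and for these $|w_b-w_a|\le Cw_a/\ell$.

In the occupation basis, $[h_a,h_b]$ consists of boundedly many moves of at most two particles. Its matrix elements are at most $C\sum_{x\in a\cup b}(n_x+1)^2$. For a site and an edge, this holds because one hop changes $h_x$ by at most $C(n_x+1)$. A move changes $\mathcal M$ by at most $C\mathcal M^{1/2}\le C\mathcal M/k$, so it changes $\mathcal M^j$ by a bounded factor when $0\le j\le k+1$. Since also $n+1\le C(n^2+k^2)/k$, the Schur test gives
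\[
\|\mathcal M^j\mathcal T\mathcal M^{-j-1}\|\le C/k,\qquad
\|\mathcal M^j[H^g,\mathcal K]\mathcal M^{-j-1}\|\le C/\ell\qquad(0\le j\le k).
\]
By the first bound, $\mathcal K^j\mathcal M^{-j}$ is a product of $j$ factors $1+O(1/k)$. It is therefore bounded by $C$ for $j\le k$, and so is its inverse. The second bound now gives $\|[H^g,\mathcal K^k]\mathcal K^{-k}\|\le Ck/\ell$. By Gronwall's inequality,
\[
\|\mathcal M^ke^{-itH^g}\one(\hat E_w\le\mu)\|\le(C\mu)^k .
\]
The norm in the statement is thus at most $(C_1\mu)^{1-k}(C\mu)^k$, and we take $C_1$ large.
\end{proof}

\section{Crossing a shell}

Fix $o\in X$ and integers $k,r,Q$, with $k$ large, such that
\begin{equation}\label{range}
r\ge3k,\qquad r^d\le e^{k/10},\qquad k\le Q\le e^{k/10}.
\end{equation}
Let $H^Q$ be $H^g$ with $g_x(n)=\one(n<Q)$, and let $\tau^Q$ be its dynamics. In this section we work on the finite-dimensional space where all $n_x\le Q$.

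A \emph{shell of thickness $\ell$} is a set $S=\{x\in X:a<\dist(x,o)\le a+\ell\}$ with $0\le a\le r-\ell$. Its inside is $\{\dist(\cdot,o)\le a\}$ and its outside is $\{\dist(\cdot,o)>a+\ell\}$. Put
\[
\delta(S,\cE,T)=\sup\|P[\tau^Q_tB,O]P\|,\qquad P=\one(\hat E_S\le\cE).
\]
The supremum runs over $|t|\le T$ and over $\|B\|,\|O\|\le1$, with $B$ supported inside and $O$ outside. Let $C_2=2C_1$.

\begin{proposition}\label{shell}
Let $\epsilon\in(0,1)$, $\cE\ge k^2r$, and $Q\ge3(C_2\cE)^{1/2}$. The shell $S$ of thickness $r$ satisfies
\[
\delta\big(S,\cE,c(r/k)^{5/4-\epsilon}\cE^{-1/4}\big)\le(rQ)^Ce^{-k}.
\]
\end{proposition}

We first note a consequence of Proposition \ref{energy}. Let $S$ have thickness $3\ell$ with $\ell\ge k$, and let $S'$ be its middle third. Take $w_x=e^{-ku_x/\ell}$, where $u_x$ is the distance from $\dist(x,o)$ to the range of radii of $S'$. The sites not in $S$ contribute at most $CQ^2r^de^{-k/2}\le1$ to $\hat E_w$. Hence, for $\mu\ge k^2$ and $|t|\le\ell/k$,
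\begin{equation}\label{third}
\|\one(\hat E_{S'}>C_2\mu)e^{-itH^Q}\one(\hat E_S\le\mu)\|\le e^{-k}.
\end{equation}

\begin{lemma}[Thin shells]\label{thin}
If $S$ has thickness $3k$ and $k^2\le\cE_0\le\cE$, then $\delta(S,\cE_0,c\,\cE_0^{-1/4})\le(rQ)^Ce^{-k}$.
\end{lemma}

We postpone the proof of the lemma.

\begin{proof}[Proof of Proposition \ref{shell}]
Fix an integer $D\ge C_2$ with $D(D/C_2)^{1/4}\ge(9D)^{5/4-\epsilon}$. Let $\ell_i=3k(9D)^i$, and let $n$ be the largest index with $\ell_n\le r$. Put
\[
\cE_i=(C_2/D)^{n-i}\cE,\qquad T_i=cD^i\cE_0^{-1/4},
\]
with $c\le1/D$ as in Lemma \ref{thin}. Then $\cE_0\ge3k^3\ge C_2k^2$ and $T_{i+1}\le\ell_i/k$. Let $\delta_i$ be the maximum of $\delta(S,\cE_i,T_i)$ over the shells of thickness $\ell_i$. We claim that
\begin{equation}\label{rec}
\delta_{i+1}\le C\,4^{3D}D(\delta_i+e^{-k}).
\end{equation}
Since $n\le\ln r$ and $T_n\ge c(r/k)^{5/4-\epsilon}\cE^{-1/4}$, the proposition follows from \eqref{rec} and Lemma \ref{thin}.

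Divide a shell $S$ of thickness $\ell_{i+1}$ into $3D$ shells of thickness $3\ell_i$. Call one of them bad if its energy exceeds $\cE_i/C_2$. On the range of $P=\one(\hat E_S\le\cE_{i+1})$, fewer than $D$ of them are bad. Write $P=\sum_\alpha P_\alpha$ according to the set $\alpha$ of bad shells.

Fix two such sets $\alpha,\alpha'$. There are $D$ shells that belong to neither. Let $S_1,\dots,S_D$ be their middle thirds, in increasing order of radius, and put $P^{(j)}=\one(\hat E_{S_j}\le\cE_i)$. For $|t|\le T_{i+1}$, define
\[
B_0=B,\qquad B_j=\mathbb E_j\,\tau^Q_{t/D}B_{j-1},
\]
where $\mathbb E_j$ is the Haar average over conjugations by unitaries supported outside $S_j$, as in \cite{BHV}. Then $\|B_j\|\le1$, and $B_j$ is supported inside $S_{j+1}$. These unitaries commute with $P^{(j)}$, so
\[
\|P^{(j)}(\tau^Q_{t/D}B_{j-1}-B_j)P^{(j)}\|\le\delta_i .
\]
By \eqref{third}, $\|(1-P^{(j)})e^{-isH^Q}P_\alpha\|\le e^{-k}$ for $|s|\le T_{i+1}$, and likewise for $\alpha'$. The identity
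\[
\tau^Q_tB-B_D=\sum_{j=1}^D\tau^Q_{(D-j)t/D}\big(\tau^Q_{t/D}B_{j-1}-B_j\big)
\]
therefore gives $\|P_\alpha(\tau_t^QB-B_D)P_{\alpha'}\|\le D(\delta_i+4e^{-k})$. An operator $O$ outside $S$ commutes with $B_D$, $P_\alpha$, and $P_{\alpha'}$. Summing over $\alpha,\alpha'$ proves \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{thin}]
Let $S'$ be the middle third of $S$ and $q=(C_2\cE_0)^{1/2}$. Fix a smooth $\chi$ with $\one_{[-1,2]}\le\chi\le\one_{[-2,3]}$. Let $H'$ be obtained from $H^Q$ by taking $g_x(n)=\chi(n/q)$ for $x\in S'$. The difference $H^Q-H'$ has norm at most $Cr^dQ$ and annihilates the configurations with $\hat E_{S'}\le C_2\cE_0$. By \eqref{third} and Duhamel's formula,
\[
\|(e^{-itH^Q}-e^{-itH'})P\|\le Cr^dQe^{-k}\qquad(|t|\le1).
\]
Since $P$ commutes with $O$, we may replace $H^Q$ by $H'$. We may also assume $B=B^*$ and $t\ge0$.

Let $H''$ be $H'$ without the edges that join $S'$ to its outside, and let $B_t$ be the evolution of $B$ under $H''$. Then $B_t$ commutes with $O$. For $x\in S'$, put
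\[
u_x(t)=\|[\tilde b_x,B_t]\|+\|[n_x,B_t]\|\le CQ .
\]
By Duhamel's formula, it suffices to show that $u_x(t)\le CQe^{-k}$ on the outermost layer of $S'$. We have
\[
[\tilde b_x,H'']=Un_x\tilde b_x-J\theta(n_x)\sum_{y\sim x}\tilde b_y,\qquad
[n_x,H'']=-J\sum_{y\sim x}(\tilde b_x^*\tilde b_y-\tilde b_y^*\tilde b_x),
\]
where $\theta(n)=(n+1)\chi(n/q)^2-n\chi((n-1)/q)^2$. As a function of $n/q$, $\theta$ has bounded support and is bounded in $C^3$, uniformly in $q$. By Fourier inversion, $\|[\theta(n_x),B_t]\|\le C\|[n_x,B_t]\|$.

Now use $\partial_t[a,B_t]=i[H'',[a,B_t]]+i[[a,H''],B_t]$ for $a=\tilde b_x$ and $a=n_x$. The only term with a coefficient of order $q$ is $iUn_x[\tilde b_x,B_t]$. Together with the commutator with $H''$, it generates the flow $Z\mapsto e^{it(H''+Un_x)}Ze^{-itH''}$, which preserves norms. Every other term contains at most one factor $\tilde b$ or $\tilde b^*$ besides the commutator, and $\|\tilde b_y\|\le C\sqrt q$ on $S'$. Thus
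\[
u_x(t)\le C\sqrt q\int_0^t\max_{y\in S':\,\dist(x,y)\le1}u_y(s)\,ds
\]
for all $x\in S'$ not in the innermost layer. Iterating $k-1$ times gives $u_x(t)\le CQ(C\sqrt q\,t)^{k-1}/(k-1)!$ on the outermost layer. This is at most $CQe^{-k}$ for $t\le c/\sqrt q$.
\end{proof}

\section{Reduction to the ball}

\begin{proof}[Proof of Theorem \ref{upper}]
We may assume $\epsilon<1$ and $t>0$. Put
\[
k=\lceil r^{\epsilon/3}\rceil,\qquad \mu=C_1k^2\cE,\qquad \cE'=eC_1\mu,\qquad Q=\lceil3(C_2\cE')^{1/2}\rceil .
\]
We may assume that $k$ is large and that \eqref{range} holds, since otherwise the asserted bound exceeds $2$. Call a quantity \emph{small} if it is at most $C(\cE|[Y]_R|)^Ce^{-k}$.

Proposition \ref{shell}, applied with $\epsilon/3$ and $\cE'$, covers times up to some $T\ge cr^{1-\epsilon}(r/\cE)^{1/4}$. Let $n=\lceil t/T\rceil$ and $Y_j=[Y]_{j(r+1)}$. The hypothesis on $R$ gives $Y_n\subset[Y]_R$. Let $H_j$ be the operator $H^Q$ on $Y_j$, with dynamics $\tau^j$. Define
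\[
B_0=\Pi_Q(Y)B\Pi_Q(Y),\qquad B_j=\tau^j_{t/n}B_{j-1},\qquad B(t)=B_n .
\]
Each $B_j$ is supported in $Y_j$ and commutes with $\Pi_Q(Y_{j'})$ for $j'\ge j$.

Let $\hat E_z$ be $\hat E_w$ with $w_x=e^{-\dist(x,z)/r}$, and let $P=\prod_{z\in[Y]_R}\one(\hat E_z\le\mu)$. By Proposition \ref{energy} and a union bound, $\|\hat E_z(1-P)e^{-isH}\Pi\|$ is small for $|s|\le r$ and $z\in[Y]_R$. On the range of $P$, all occupations in $[Y]_{R+1}$ are less than $Q$. In particular, $\Pi\tau_t(B-B_0)\Pi$ is small.

Telescoping and Duhamel's formula write $\tau_tB_0-B_n$ as an integral, over a total time $t$, of operators
\[
\tau_{s'}\big(i[H-H_j,\tau^j_sB_{j-1}]\big),\qquad 0\le s\le T,\quad 0\le s'\le t .
\]
We place these between two factors $\Pi$. The terms of $H$ that do not meet $Y_j$ drop out. In the other hopping terms we may replace $b_x$ by $\tilde b_x=\one(n_x<Q)b_x$, and we may then insert $P$ on both sides of the commutator. Both steps cause a small error, because a hopping term at $z$ is bounded relative to $\hat E_z$.

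The edges within $Y_j$ now cancel against $H_j$. An edge from $x\in Y_j$ to $y\notin Y_j$ contributes $\tilde b_y^*[\tilde b_x,\tau_s^jB_{j-1}]$ and a term with the adjoints exchanged. Let $\hat E'_x$ be the part of $\hat E_x$ on $Y_j$. The projection $P'=\one(\hat E'_x\le\mu)\Pi_Q(Y_j)$ satisfies $P'\ge P$ and commutes with $\tilde b_y$. So it remains to bound
\[
P'[\tilde b_x,\tau_s^jB_{j-1}]P'=P'e^{isH_j}[\tau^j_{-s}\tilde b_x,B_{j-1}]e^{-isH_j}P' .
\]
Let $S$ be the shell of thickness $r$ around $x$ in $Y_j$. By Proposition \ref{energy}, $\|\one(\hat E_S>\cE')e^{-isH_j}P'\|\le e^{-k}$. Since $\dist(x,Y_{j-1})>r$, Proposition \ref{shell} shows that the last display is small.
\end{proof}

\section{Sound in a weakly anharmonic chain}\label{sec:sound}

We turn to the lower bound. Consider self-adjoint fields $\xi_j$, $j\in\Z/2L\Z$, with
\begin{equation}\label{ccr}
[\xi_j,\xi_{j+1}]=i,\qquad[\xi_j,\xi_{j'}]=0\quad\text{for }j'\ne j\pm1 .
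\end{equation}
The pair $\xi_{2x},\xi_{2x+1}$ forms the \emph{cell} $x$. A \emph{state} $\av\cdot$ is a density matrix in a regular representation of \eqref{ccr}. The sums $\sum_x\xi_{2x}$ and $\sum_x\xi_{2x+1}$ are central. By the Stone--von Neumann theorem their values label the irreducible representations, and every state is a mixture of states in these.

For $s\in\R^{2L}$, the shift $\xi\mapsto\xi+s$ preserves \eqref{ccr}, so it acts on states. We write $O(s)$ for the shift of an operator $O$, and $\partial_jO$ for its derivative in $s_j$ at $s=0$. The Euclidean norm is $|\cdot|$, and $(\nabla v)_j=v_{j+1}-v_{j-1}$. Note that $[\xi_j,O]=i(\nabla\partial O)_j$.

Let
\[
\Hch=\tfrac12\sum_j\xi_j^2+\cR ,
\]
where $\cR$ is the sum of all $L$ translates of countably many self-adjoint operators $\cR_\alpha$. Each $\cR_\alpha$ is a polynomial in entire functions of the fields in an interval of at most $k_\alpha$ cells. We assume that
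\begin{equation}\label{Rhyp}
\sum_\alpha k_\alpha\sup_{\max_j|\operatorname{Im}s_j|\le2}\|\cR_\alpha(s)\|\le\varepsilon .
\end{equation}
The terms of $\cR$ that meet a given cell then have total norm at most $\varepsilon$. Cauchy's estimate, applied to each term, gives for real $s$
\begin{equation}\label{hess}
\|\cR(s)-\cR-s\cdot\partial\cR\|\le C\varepsilon|s|^2 .
\end{equation}

Fix an integer $K\ge2$ and let $L=K\ell$. Put $\gamma=\varepsilon^{1/2}$, and let $(\cA v)_j=\ell^{-1}\sum_{i=0}^{\ell-1}v_{j+2i}$ be a moving average. Constants in this section depend only on $K$.

\begin{proposition}[Wave equation]\label{sound}
Let $\varepsilon$ be small and $\ell\ge4/\gamma$. There are $C_0\ge1$ and a $2$-periodic vector $z$ with $|z_j|\le1$ such that the following holds. Put
\[
G=\Hch-(1-\gamma)z\cdot\xi,\qquad E_0=\inf_{\rm states}\av G,\qquad\cW=\av G-E_0+C_0 .
\]
For $|\varphi|\le2$, put $X_\varphi=\varphi\cdot\cA(\xi-z)$.
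\begin{enumerate}
\item[(a)] In an irreducible representation, every $\Psi$ in the range of $\one(G\le E_0+W)$ satisfies $\|e^{\pm\xi_j}\Psi\|\le C_W\|\Psi\|$.
\item[(b)] Every state satisfies $\av{X_\varphi^2}\le C\cW$.
\item[(c)] Every state with $\cW<\infty$, evolved by $\Hch$, satisfies
\[
\big|\av{X_\varphi}_t-\varphi\cdot\cA e^{t\nabla}(\av\xi_0-z)\big|\le4|t|\,|\nabla\varphi|\sqrt{\gamma\cW}.
\]
\end{enumerate}
\end{proposition}

The operator $G-\Hch$ is central, so $\cW$ is conserved. It is essential that $\cW$ is the \emph{total} excess energy and that $L$ may be arbitrarily large compared with $1/\varepsilon$.

Partition the ring into $K$ blocks of $\ell$ cells. Let $\cP$ be the orthogonal projection onto the vectors that are $2$-periodic on each block.

\begin{lemma}[Convexity inequality]\label{convex}
One can choose $z$ and $C_0$ such that, for every state and every such partition,
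\begin{equation}\label{key}
\cW\ge\tfrac{1-\gamma}2|\cP(\av\xi-z)|^2 .
\end{equation}
Moreover, $\xi_j^2\le4(G-E_0+C_0)$ for all $j$.
\end{lemma}

\begin{proof}
For a block $I$, let $H_I$ consist of the terms of $\Hch$ whose interval lies in $I$. For $v\in\R^2$, let $e(v)$ be the infimum of $\av{H_I}$ over states of the fields in $I$ in which the averages of the even and of the odd fields have expectations $v$. If $\cR=0$, shifting shows that $e(v)=e_0+\ell|v|^2/2$. In general,
\[
|e(v)-e_0-\ell|v|^2/2|\le\varepsilon\ell .
\]
Hence $e(v)-(1-\gamma)\ell|v|^2/2$ is bounded below. Choose a point $z\in\R^2$ at which it is within $1$ of its infimum. Comparison with $v=0$ gives $|z|^2\le4\varepsilon/\gamma+2/(\gamma\ell)\le1$. With $\lambda=(1-\gamma)z$ and $g=e(z)-\ell\lambda\cdot z$, the choice of $z$ means that
\[
e(v)-\ell\lambda\cdot v\ge g+\tfrac{1-\gamma}2\ell|v-z|^2-1\qquad\text{for all }v .
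\]
Extend $z$ periodically. Summing over the blocks gives, for every state of the ring,
\[
\av G\ge Kg+\tfrac{1-\gamma}2|\cP(\av\xi-z)|^2-CK .
\]

To obtain \eqref{key}, we show that $E_0\le Kg+CK$. Take $K$ independent copies of a block state that attains $e(z)$ up to $1$. At each junction, take an independent canonical pair $[\mathsf q,\mathsf p]=i$ in its Gaussian vacuum. Add $\mathsf q$ to the last field of the left block and $\mathsf p$ to the first field of the right block. The new fields satisfy \eqref{ccr}. Their means are unchanged, and each junction costs energy at most $C$.

For the last assertion, start from any state and replace
\[
(\xi_{j-1},\xi_j,\xi_{j+1})\quad\text{by}\quad(\xi_{j-1}+\mathsf q,\ \mathsf p,\ \xi_{j+1}-\mathsf q).
\]
This preserves \eqref{ccr}, so the new energy is at least $E_0$. It is also at most $\av G-\av{\xi_j^2/2-\lambda_j\xi_j}+C$. The claim follows after increasing $C_0$.
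\end{proof}

\begin{proof}[Proof of Proposition \ref{sound}]
(c) Put $\zeta=\av\xi-z$ and $F=\av{\partial G}$. By \eqref{hess},
\begin{equation}\label{shift}
\av{G(s)}\le\av G+F\cdot s+\tfrac{1+\gamma}2|s|^2 .
\end{equation}
Apply \eqref{key} to the state shifted by $s=\cP s$. This gives
\[
\cW+(F-(1-\gamma)\zeta)\cdot s+\gamma|s|^2\ge0 .
\]
Optimizing over $s$ yields $|\cP(F-(1-\gamma)\zeta)|^2\le4\gamma\cW$. By \eqref{key}, also $|\cP\zeta|^2\le4\cW$. The average of $|\cP v|^2$ over the $\ell$ translates of the partition is $|\cA v|^2$. Therefore
\begin{equation}\label{closure}
|\cA\zeta|\le2\sqrt\cW,\qquad|\cA(F-\zeta)|\le4\sqrt{\gamma\cW}.
\end{equation}
The equation of motion is $\dot\zeta=\nabla F=\nabla\zeta+\nabla(F-\zeta)$. Since $\nabla$ is antisymmetric and commutes with $\cA$, Duhamel's formula and \eqref{closure} give (c).

(b) Let $X=X_\varphi$, and let $f^2$ be the standard normal density. Measure $X$ with the Kraus operators $f(X-y)$, $y\in\R$, and let $\av\cdot_y$ be the state conditioned on the outcome $y$. Averaged over $y$, the measurement is conjugation by $e^{iuX}$ with a centered Gaussian $u$. This is a shift of length at most $4|u|$, so by \eqref{shift} it raises $\av G$ by at most $C$. The first bound in \eqref{closure}, applied to each conditioned state, gives $\mathbb E\av X_y^2\le C\cW$. The mean conditional variance of $X$ is at most $\mathbb E\av{(X-y)^2}_y=1$. Adding the two gives (b).

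(a) In an irreducible representation, $G$ is a bounded perturbation of a positive definite harmonic oscillator, so it has compact resolvent. Let $f=e^{\pm\xi_j}$. Then $fGf^{-1}=G(s)$, where $s_{j+1}=-s_{j-1}=\pm i$ and the other components vanish. By \eqref{Rhyp}, conjugation of $G$ by $e^{i\sigma\xi_j}$ extends to an analytic family of type (A) for $|\operatorname{Im}\sigma|<2$. In this situation, eigenvectors of discrete eigenvalues lie in the domain of $e^{i\sigma\xi_j}$ throughout the strip (O'Connor's lemma, \cite[Section XIII.11]{RS}). Hence $\mu=\|f\one(G\le E_0+W)\|$ is finite.

We have $\operatorname{Re}G(s)\ge G-C$, and $G-E_0$ preserves the spectral subspace. For a unit vector $\Psi$ in it, Lemma \ref{convex} gives
\[
\tfrac14\|\xi_jf\Psi\|^2\le\operatorname{Re}\av{f\Psi,f(G-E_0)\Psi}+C\|f\Psi\|^2\le(W+C)\mu^2 .
\]
Insert this into $\|f\Psi\|^2\le e^{2u}+u^{-2}\|\xi_jf\Psi\|^2$, with $u^2=8(W+C)$. We obtain $\mu^2\le2e^{2u}$.
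\end{proof}

\section{Reduction to the chain}

From now on $\Lambda=(\Z/L\Z)^d$ with $L$ even. We may assume $J,U>0$. Indeed, $b_x\mapsto(-1)^{x_1+\dots+x_d}b_x$ changes the sign of $J$, and complex conjugation exchanges the dynamics of $H$ and $-H$. Both preserve the statement of Theorem \ref{lower}. Put
\[
\hbar=\nu^{-1/4},\qquad\beta=(2J/U)^{1/4},\qquad\omega=\sqrt{2JU\nu},\qquad M=\lfloor\nu^a\rfloor .
\]
Finitely many absolute powers $M^C$ will occur. We fix $a>0$ so small that each of them is at most $\hbar^{-1/2}$, and we take $\kappa_0=a/3$. Then $\nu^{1/2}\le L\le e^{\sqrt M}$, so $L^Ce^{-cM}\to0$ as $\nu\to\infty$ for all fixed $C,c$.

\subsection{Phase representation}
Write sites as $(x,y)$ with $x\in\Z/L\Z$. The line is $\{y=0\}$. Let $P_x$ be the number of particles in the cross-section $x$, let $m_x$ be the number of those with $y\ne0$, and let $\Next=\sum_xm_x$. Fix the total number $N=\nu L+N'$, with $|N'|\le\nu L/2$.

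The $N$-particle space is the subspace $\{P_x\ge m_x\text{ for all }x\}$ of
\[
\mathcal H=\ell^2\big(\{P\in\Z^L:\textstyle\sum_xP_x=N\}\big)\otimes\mathcal F_{\rm ext},
\]
where $\mathcal F_{\rm ext}$ is the Fock space of the sites off the line, with annihilation operators $c_{x,y}$. Let $\theta_x$ be the angle conjugate to $P_x-\nu$, and put $\eta_x=\theta_{x+1}-\theta_x$. Let $\hat n_x$ be $P_x-m_x$ clipped to $[0,N]$. Up to a constant,
\begin{multline}\label{Hphase}
H=-U\nu\Next+\sum_x\Big[\frac U2(\hat n_x-\nu)^2+a_x\\
-J\big(\hat n_{x+1}^{1/2}e^{i\eta_x}\hat n_x^{1/2}+a_x'\hat n_x^{1/2}+a_x''e^{i\eta_x}+\text{h.c.}\big)\Big].
\end{multline}
Here $a_x'=\sum_{y\sim0}c^*_{x,y}$ and $a_x''=\sum_{y\ne0}c^*_{x+1,y}c_{x,y}$. The operator $a_x$ is the sum of $\frac U2\sum_{y\ne0}n_{x,y}^2$ and the hopping among the sites $(x,y)$ with $y\ne0$. Formula \eqref{Hphase} makes sense on $\mathcal H$, and the $N$-particle space reduces it.

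After Fourier transformation, vectors in $\mathcal H$ have the form $e^{iN'\theta_0}\Phi(\eta)$, where $\eta\in(\R/2\pi\Z)^L$ and $\sum_x\eta_x=0$ modulo $2\pi$. We now unwrap these angles. Fix $N''\in\Z$, and let
\[
\mathcal H^\flat=L^2\big(\{\eta\in\R^L:\textstyle\sum_x\eta_x=2\pi N''\}\big)\otimes\bigotimes_x\mathfrak h_x ,
\]
where $\mathfrak h_x$ is the part of the Fock space of the off-line sites of cross-section $x$ with $m_x\le M$. On both $\mathcal H$ and $\mathcal H^\flat$, for $k\in\R^L$,
\[
(e^{ik\cdot(P-\nu)}\Phi)(\eta)=e^{iN'k_0}\Phi\big((\eta_x+k_{x+1}-k_x)_x\big).
\]
On $\mathcal H^\flat$ we take this as the definition of $P$. The fields
\begin{equation}\label{fields}
\xi_{2x}=\hbar(P_x-\nu)/\beta,\qquad\xi_{2x+1}=\beta\eta_x/\hbar
\end{equation}
represent \eqref{ccr} irreducibly on the first factor of $\mathcal H^\flat$. Their central sums are $\hbar N'/\beta$ and $2\pi\beta N''/\hbar$.

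Let $\cJ_0:\mathcal H^\flat\to\mathcal H$ be the partial isometry that restricts to $(-\pi,\pi)^L$ and extends by zero. Let $\cJ$ be $\cJ_0$ followed by the projection onto the $N$-particle space. For $\Phi\in\mathcal H^\flat$, put
\[
\|\Phi\|_*=\max\{\|f\Phi\|:f=e^{\pm\xi_j}\text{ or }f=e^{m_x}\}.
\]
We call a quantity \emph{negligible} if its size is at most $L^Ce^{-cM}\|\Phi\|_*$.

Let $\mathsf b$ be the convolution of $u\one(|u|\le M)$ with the standard Gaussian, and put $\xi_j^\flat=\mathsf b(\xi_j)$. The function $\mathsf b$ is entire. On the strip $|\operatorname{Im}u|\le2$ it is bounded by $8M$ and decays rapidly. For real $|u|\le M/2$ we have $|\mathsf b(u)-u|\le e^{-M}$. Define $H^\flat$ on $\mathcal H^\flat$ from \eqref{Hphase} by the substitutions
\[
\hat n_x^{1/2}\mapsto(\nu+\beta\xi^\flat_{2x}/\hbar-m_x)^{1/2},\qquad e^{\pm i\eta_x}\mapsto e^{\pm i\hbar\xi^\flat_{2x+1}/\beta},
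\]
and by compressing $a_x,a_x',a_x''$ to $\bigotimes_x\mathfrak h_x$.

\begin{lemma}\label{inter}
The following are negligible:
\begin{enumerate}
\item[(a)] $(e^{ik\cdot P}\cJ-\cJ e^{ik\cdot P})\Phi$, provided that $|k_{x+1}-k_x|\le1$ for all $x$;
\item[(b)] $\cJ_0\Phi-\one(\max_xP_x\le2\nu)\cJ\Phi$ and $\|\Phi\|-\|\cJ_0\Phi\|$;
\item[(c)] $(H\cJ-\cJ H^\flat)\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to prove (a) and (c) for $\cJ_0$. The part of $\Phi$ where $\max_x|\eta_x|>1$ is negligible. On the remaining part, $\cJ_0$ is isometric and (a) holds exactly. This proves (a) and the second half of (b).

Let $f$ be analytic on $|\operatorname{Im}u|\le1$, with $L^1$ norm at most $L^C$ on each horizontal line. Then $|\hat f(k)|\le L^Ce^{-|k|}$. Applying (a) to the frequencies $|k|\le\beta/\hbar$ shows that
\begin{equation}\label{fJ}
(f(\xi_{2x})\cJ_0-\cJ_0f(\xi_{2x}))\Phi\quad\text{is negligible.}
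\end{equation}
Take for $f$ the Gaussian smoothing of $\one(|u|\le M/2)$. Then $1-f\ge1/2$ for $|u|\ge M/2$, while $(1-f(\xi_{2x}))\Phi$ is negligible. Hence $\one(|\xi_{2x}|\ge M/2)\cJ_0\Phi$ is negligible. This proves the rest of (b).

For (c), we show that $(O\cJ_0-\cJ_0O^\flat)\Phi$ is negligible for each elementary factor $O$ in \eqref{Hphase}, where $O^\flat$ is its substitute.
\begin{itemize}
\item For $O=\hat n_x^{1/2}$, the two functions agree up to $e^{-M}$ on $|\xi_{2x}|\le M/2$. For each value of $m_x$, the substitute minus its limit at infinity satisfies \eqref{fJ}.
\item For $O=e^{\pm i\eta_x}$, both are multiplication operators, and they agree up to $e^{-M}$ on $|\xi_{2x+1}|\le M/2$.
\item The compressions matter only where some $m_x=M$.
\end{itemize}
Each $O$ has norm at most $L^C$ on vectors with all $m_x\le M+1$. Each $O^\flat$ has norm at most $L^C$ with respect to $\|\cdot\|_*$, because conjugation by $e^{\pm\xi_j}$ shifts the neighboring fields by $\pm i$. So the factors can be exchanged one at a time.
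\end{proof}

\subsection{Normal form}
A \emph{letter} is one of the operators $\xi_j^\flat$, $m_x$, $M^3\cdot1$, or a compression of $a_x,a_x',a_x''$ or of an adjoint. A letter has norm at most $M^3$, even after a shift with $|\operatorname{Im}s_j|\le2$. It changes each $m_x$ by at most one. A \emph{word} $w$ is a product of $|w|$ letters, together with an interval of at most $2|w|$ cells that contains them. Each word changes $\Next$ by a definite amount, its \emph{charge}.

For a formal combination $O=\sum_wO_ww$, let $O^\Sigma$ be the sum of its $L$ translates, and put
\[
|O|_\kappa=\sum_w|O_w|(e^\kappa M^3)^{|w|}.
\]
Two words commute unless their intervals overlap or are adjacent. Omitting the commuting pairs, we regard ${\rm ad}_SO=[S^\Sigma,O]$ as a combination of words again. For $0<\delta\le1$,
\begin{equation}\label{ad}
\frac1{j!}|{\rm ad}_S^jO|_{\kappa-\delta}\le(C\delta^{-2}|S|_\kappa)^j|O|_\kappa .
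\end{equation}
Indeed, a word of $O$ and words $w_1,\dots,w_j$ of $S$, of total length $n$, produce at most $\prod_iC|w_i|n$ words of length $n$. Now use $n^j\le j!(2/\delta)^je^{\delta n/2}$ and $|w_i|\le(2/\delta)e^{\delta|w_i|/2}$.

Let $\Omega$ be the vacuum in $\bigotimes_x\mathfrak h_x$.

\begin{lemma}\label{normal}
There are a perturbation $\cR$ satisfying \eqref{Rhyp} with $\varepsilon=\hbar^{1/2}$, and anti-self-adjoint operators $S_1^\Sigma,\dots,S_M^\Sigma$ with $\sum_i|S_i|_3\le\hbar^2M^C$. As combinations of words they do not depend on $N',N''$. The unitary $\Gamma=e^{-S_1^\Sigma}\cdots e^{-S_M^\Sigma}$ has the following properties.
\begin{enumerate}
\item[(a)] $\|\Gamma^{\pm1}\Phi\|_*\le C\|\Phi\|_*$, and $|\Gamma O\Gamma^*-O|_2\le\hbar^2M^C|O|_3$.
\item[(b)] For $\Phi=\Psi\otimes\Omega$, the vector $(\Gamma^*H^\flat\Gamma-\omega\Hch-{\rm const})\Phi$ is negligible.
\end{enumerate}
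Moreover, $\cR$ is the sum of the translates of a combination of words of $|\cdot|_3$-norm at most $\varepsilon$.
\end{lemma}

\begin{proof}
Expand the square roots and exponentials in $H^\flat$ into power series. The square root is $\nu^{1/2}(1+\beta\hbar^3\xi^\flat_{2x}-\hbar^4m_x)^{1/2}$, and $\hbar M^3\ll1$, so the series converge in $|\cdot|_4$. Our choice of $\beta$ and $\omega$ gives
\[
H^\flat/\omega={\rm const}-\varpi\Next+(V_0+V_1+V_2)^\Sigma,\qquad\varpi=U\nu/\omega\ge c\hbar^{-2}.
\]
Here $V_0=\frac12(\xi_0^\flat)^2+\frac12(\xi_1^\flat)^2$, the term $V_1$ is a fixed multiple of $a_0'+a_0'^*$, and $|V_2|_4\le\hbar M^C$.

Consider an operator $-\varpi\Next+(D+O)^\Sigma$, where $D$ has charge zero and $O=\sum_{n\ne0}O_n$ is decomposed by charge. Put $S=-\sum_nO_n/(n\varpi)$. Then $S^\Sigma$ is anti-self-adjoint and $[S^\Sigma,-\varpi\Next]=-O^\Sigma$. Conjugation by $e^{S^\Sigma}$ replaces $O$ by
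\[
\sum_{j\ge1}\Big(\frac{{\rm ad}_S^j(D+O)}{j!}-\frac{{\rm ad}_S^jO}{(j+1)!}\Big).
\]
As long as $|D|_\kappa+|O|_\kappa\le M^C$, estimate \eqref{ad} with $\delta=1/M$ bounds the $|\cdot|_{\kappa-\delta}$-norm of this sum by $\hbar^2M^C|O|_\kappa\le\hbar|O|_\kappa$. We move its neutral part into $D$ and repeat, $M$ times in all, from $\kappa=4$ to $\kappa=3$. The corrections decrease geometrically. Since $V_1$ has no neutral part, at the end
\[
|O|_3\le\hbar^MM^C,\qquad|D-V_0|_3\le\hbar M^C .
\]

The operator $D^\Sigma$ preserves the space of vectors $\Psi\otimes\Omega$. Let $\cR$ be the expectation of $(D-V_0)^\Sigma$ in $\Omega$. This operation replaces the off-line letters of each word by $M^3\cdot1$ and multiplies the word by a number of modulus at most one. Taking self-adjoint parts term by term gives \eqref{Rhyp}. Since $(\xi_j^2-(\xi_j^\flat)^2)\Phi$ is negligible, (b) follows.

The second bound in (a) follows from $M$ further applications of \eqref{ad}. For the first, let $f$ be one of the weights in $\|\cdot\|_*$. Then $\|fS_i^\Sigma f^{-1}-S_i^\Sigma\|\le C|S_i|_2$, and hence $\|fe^{\pm S_i^\Sigma}f^{-1}\|\le e^{C|S_i|_2}$.
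\end{proof}

We apply Proposition \ref{sound} to this $\Hch$; its hypothesis on $\ell$ holds because $L\ge\hbar^{-2}$. Fix $W$, and let $\Phi=\Psi\otimes\Omega$ with $\Psi$ in the range of $\one(G\le E_0+W)$ and $\|\Psi\|\le1$. By Proposition \ref{sound}(a), $\|e^{-it\Hch}\Phi\|_*\le C_W$ for all $t$. Lemmas \ref{inter}(c) and \ref{normal} and Duhamel's formula then give, up to a phase,
\begin{equation}\label{dyn}
e^{-itH/\omega}\cJ\Gamma\Phi=\cJ\Gamma e^{-it\Hch}\Phi+o(1),\qquad|t|\le L .
\end{equation}
Here and below, $o(1)$ refers to $\nu\to\infty$ and is uniform in $L$.

\section{Completing the argument}

\begin{proof}[Proof of Theorem \ref{lower}]
\emph{Step 1: the state.}
Choose a state of the chain with $\av G\le E_0+1$ in an irreducible representation. A $2$-periodic shift with $|s_j|\le C/(\hbar L)$ moves its two central sums to values of the form $\hbar N'/\beta$ and $2\pi\beta N''/\hbar$ with integers $N',N''$. Since $L\ge\hbar^{-2}$, this shift has $|s|\le C$. Adding \eqref{shift} for $s$ and $-s$, and using $\av{G(-s)}\ge E_0$, we find $\av{G(s)}\le E_0+C$. By Lemma \ref{convex}, $|N'|\le CL/\hbar\le\nu L/2$.

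Let $\Psi_0$ be a normalized ground state of $G$ in this representation, and let $\Phi_0=\Psi_0\otimes\Omega$. Then $\cW\le C$ for $\Phi_0$, and $\|\Phi_0\|_*\le C$. Let $\psi$ be the normalization of $\one(\max_xP_x\le2\nu)\cJ\Gamma\Phi_0$. By Lemma \ref{inter}(b), $\psi=\cJ\Gamma\Phi_0+o(1)$.

Let $\rho$ be the average of $|\psi\rangle\langle\psi|$ over all translations of the torus. In each cross-section, $\psi$ has at most $2\nu$ particles on the line and at most $M\le\nu^{1/2}$ particles off it. This gives \eqref{dens}.

\emph{Step 2: the operators.}
Fix a real smooth function $f$ on $\R/\Z$, supported in $(-\frac1{16},\frac1{16})$, such that $\sigma=-f'$ has $L^2$ norm one. Put
\[
A=\exp\Big(iL^{1/2}\sum_xf(x/L)\xi_{2x}\Big),\qquad
\varphi_{2x}=-L^{-1/2}\sigma(x/L-\tfrac14),\qquad\varphi_{2x+1}=0 .
\]
Let $X=X_\varphi$ and $B=\sin(X/\Theta)$, where the constant $\Theta\ge1$ is chosen below. By \eqref{fields}, $A$ and $B$ are functions of the $P_x$, and so they are defined on both $\mathcal H^\flat$ and Fock space. For $K\ge4$ their supports are at distance at least $L/8$. Lemma \ref{inter}(a) applies to $A$ and to $e^{\pm iX/\Theta}$.

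We have $A^*\xi A=\xi+s$, where $s_{2x}=0$ and $s_{2x+1}=L^{-1/2}\sigma(x/L)+O(L^{-3/2})$. The flow $e^{t\nabla}$ is orthogonal, and it is a finite difference scheme for the wave equation. For $0\le t\le L$, the even components of $e^{t\nabla}s$ therefore equal
\[
\tfrac12L^{-1/2}\big[\sigma((x+t)/L)-\sigma((x-t)/L)\big]
\]
up to an error of Euclidean norm $O(1/L)$. We fix a large even $K$, so that
\begin{equation}\label{dalembert}
\varphi\cdot\cA e^{L\nabla/4}s=\tfrac12+O(1/K)+o(1)\ge\tfrac13 .
\end{equation}

\emph{Step 3: the perturbed state.}
For $u\in\{0,\pm1\}$, let $\Phi_u=\Gamma^*A^u\Gamma\Phi_0$, and let $\av\cdot^{u}$ be its expectation. Then $\|\Phi_u\|_*\le C$. We claim that
\begin{equation}\label{three}
|\av\xi^1-\av\xi^0-s|=o(1),\qquad\av G^1\le E_0+C,\qquad\av\Next^1=o(1).
\end{equation}
In these expectations we may exchange $\xi_j$ and $\xi_j^\flat$, before or after conjugating by $\Gamma$, with a negligible error. Lemma \ref{normal}(a) then lets us replace
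\[
\Gamma\xi_j\Gamma^*\ \text{by}\ \xi_j+O_j,\qquad
\Gamma G\Gamma^*\ \text{by}\ G+O^\Sigma,\qquad
\Gamma\Next\Gamma^*\ \text{by}\ \Next+\tilde O^\Sigma,
\]
where $O_j,O,\tilde O$ have $|\cdot|_2$-norm at most $\hbar$. Conjugation by $A^u$ shifts these operators by $us$.

By Cauchy's estimate, $\|O_j(s)-O_j\|\le C\hbar L^{-1/2}$. This proves the first claim. As in \eqref{hess}, the second differences satisfy
\[
\av G^1+\av G^{-1}-2\av G^0\le C,\qquad
\av\Next^1+\av\Next^{-1}-2\av\Next^0\le C\hbar .
\]
The other two claims follow, since $G\ge E_0$, $\Next\ge0$, and $\av\Next^0=0$.

\emph{Step 4: the signal in the chain.}
Evolve $\Phi_0$ and $\Phi_1$ by $\Hch$ for time $L/4$, and denote the resulting expectations by $\av\cdot_*^u$. Both states have $\cW\le C$, and $|\nabla\varphi|\le C/L$. Proposition \ref{sound}(b,c), \eqref{dalembert}, and \eqref{three} give
\[
\av X_*^1-\av X_*^0\ge\tfrac14,\qquad\av{X^2}_*^u\le C\quad(u=0,1).
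\]
Since $|\sin v-v|\le v^2$, a large fixed $\Theta$ gives
\begin{equation}\label{signal}
\av B_*^1-\av B_*^0\ge\frac1{4\Theta}-\frac{2C}{\Theta^2}=:2c>0 .
\end{equation}

\emph{Step 5: return to the Bose--Hubbard model.}
Let $\Phi_u'$ be the projection of $\Phi_u$ onto the subspace where $G\le E_0+W$ and $\Next=0$. By \eqref{three} and Markov's inequality, $\|\Phi_u-\Phi_u'\|\le CW^{-1/2}+o(1)$. By Lemma \ref{inter}(a), $A^u\psi=\cJ\Gamma\Phi_u+o(1)$. We apply \eqref{dyn} to $\Phi'_u$. At $t=L/(4\omega)$, up to a phase,
\[
e^{-itH}A^u\psi=\cJ\Gamma e^{-iL\Hch/4}\Phi_u'+O(W^{-1/2})+o(1).
\]
By Lemma \ref{inter}(a,b), the expectation of $B$ in the first term on the right equals the expectation of $\Gamma^*B\Gamma$ in $e^{-iL\Hch/4}\Phi'_u$, up to $o(1)$.

The operator $X$ generates a shift whose components are $O(L^{-3/2})$. Hence $\|[S_i^\Sigma,X]\|\le CL^{-1/2}|S_i|_2$, and so $\|\Gamma^*B\Gamma-B\|=o(1)$. Altogether,
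\[
\av{A^u\psi,\tau_t(B)A^u\psi}=\av B_*^u+O(W^{-1/2})+o(1),\qquad u=0,1 .
\]
Take first $W$ and then $\nu$ large. By \eqref{signal}, the two expectations differ by at least $c$.

Steps 2--5 apply, with the same $\psi$ and the same constants, to every translate of the pair $(A,B)$ along the line. Transverse translations fix $A$ and $B$. The difference is therefore at least $c$, with the same sign, in every translate of $\psi$, and hence in $\rho$.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}

We use that, for a projection $\Pi$ and a bounded operator $Z$,
\begin{equation}\label{tail}
\|\rho^{1/2}Z\rho^{1/2}\|_1\le\|\Pi Z\Pi\|+2\|Z\|\big(\tr\rho(1-\Pi)\big)^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{upper} with $\epsilon/4$, $r=\lfloor R/4\rfloor$, and $\cE=R^{d+2\epsilon}$. Its hypotheses hold for $|t|\le R^{(5-d)/4-\epsilon}$ and large $R$. Fix $y\in Y$. Since $Y$ has diameter at most $10dR$, all the sums in the definition of $\Pi$ are bounded by
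\[
C\sum_xe^{-\dist(x,y)/r}(n_x^2+1).
\]
This operator has expectation at most $CR^d$, so $\tr\rho(1-\Pi)\le CR^{-2\epsilon}$. The same holds for $A\rho A^*$. By \eqref{tail}, we may replace $\tau_tB$ by $B(t)$ in both states, with error $CR^{-\epsilon}$. Since $B(t)$ commutes with $A$, the upper bound follows.

For the lower bound, let $L$ be the smallest multiple of $K$ that exceeds $8R$. Apply Theorem \ref{lower} with $\nu=\lfloor c_EL^{\min(d-1,4)/2}\rfloor$, where $c_E=\min(1,\sqrt{E/5})$. By \eqref{dens}, $\tr\rho n_x^2\le5\nu^2L^{1-d}\le E$. The state $A\rho A^*$ has the same occupation statistics as $\rho$. The signal arrives at a time $t\le CL/\sqrt\nu$. This is at most $CR^{(5-d)/4}$ for $d\le4$, and at most $C$ for $d\ge5$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (i), apply Theorem \ref{upper} with $r=\lceil|t|\rceil$ and $\cE=Cq^2r^d$. Then $\Pi\ge\Pi_q(\Lambda)$.

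For (ii), apply it with $\epsilon/2$, the same $r$, and $\cE=r^{d+\epsilon}$. By Minkowski's inequality, the $j$th moment of each sum in the definition of $\Pi$ is at most $C_jr^{dj}$. Hence $\tr\rho(1-\Pi)\le C_j|[Y]_R|r^{-\epsilon j}$. Take $j$ large and use \eqref{tail}.

For (iii), apply Theorem \ref{lower} with $L$ the smallest multiple of $K$ that exceeds $\exp((2\nu)^\kappa)$. For large $\nu$, \eqref{dens} gives $\tr\rho e^{n_x^\kappa}\le3$. The speed is $L/(8t)=\frac12\sqrt{2|JU|\nu}\ge c(\ln L)^{1/(2\kappa)}$.
\end{proof}

\end{document}
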